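# The $L^1$-Stokes semigroup on rough domains, and its failure on Lipschitz domains in dimension four and higher

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $\Omega\subset\mathbb R^d$ be a domain and $\mathcal D_\sigma=C^\infty_{c,\sigma}(\Omega)$. Let $H,V,X$ be the closures of $\mathcal D_\sigma$ in $L^2,H^1,L^\infty$. Let $A$ be the no-slip Stokes operator on $H$, $\mathbb P$ the orthogonal projection onto $H$, and $R_\lambda=(\lambda+A)^{-1}\mathbb P$. Thus $u=R_\lambda f\in V$ solves
$$a_\lambda(u,v):=\int \lambda u\cdot v+\nabla u:\nabla v=\int f\cdot v\qquad(v\in V).$$
Throughout, $\lambda\ne0$ and $|\arg\lambda|\le\vartheta$, where $\vartheta<\pi$ is arbitrary. Put
$$Y=L^1(\Omega;\mathbb C^d)\big/\{\nabla p\in L^1: p\in W^{1,1}_{\rm loc}(\Omega)\}.$$
On a bounded Lipschitz domain, $Y=L^1/\nabla W^{1,1}$.

We say that $\Omega$ has **property (G)** if $e^{-tA}\mathbb P$ induces a bounded analytic $C_0$-semigroup of angle $\pi/2$ on $Y$, which is compact when $\Omega$ is bounded. The dual estimate is
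$$|\lambda|\,\|R_\lambda f\|_\infty\le C\|f\|_\infty\qquad(f\in\mathcal D_\sigma).\tag{1}$$

**Previous results.** Binz and Gaudin [BG] proved (G) for bounded $C^{1,\alpha}$ domains. Estimate (1) goes back to Abe, Giga and Hieber [AG, AGH] for smooth domains. Geng and Shen [GS] proved it for bounded $C^1$ domains and bounded planar Lipschitz domains. Shen [S2] proved it for bounded Lipschitz domains in $\mathbb R^3$. By duality these results also give (G), so I count those cases as known. For Lipschitz domains with $d\ge4$, the best known range for the $L^p$ resolvent estimate is $|1/p-1/2|<1/(2d)+\varepsilon$, and [S2] records the sharp range as open.

The following three theorems are new.

**Theorem A.** Every simply connected planar domain, bounded or not, satisfies (G) and (1), with $C$ depending only on $\vartheta$. Both also hold for every bounded planar domain whose complement has finitely many components, none of them a point. No boundary regularity is assumed.

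**Theorem B.** Let $d\ge2$. Let $\Omega$ be bounded and locally the epigraph of a function $\varphi_1-\varphi_2+\varphi_3$, with $\varphi_1,\varphi_2$ convex and $\varphi_3\in C^1$. Then (G) and (1) hold.

Besides $C^1$ domains, this covers all bounded convex domains and all Lipschitz polyhedra, in every dimension.

**Theorem C.** For every $d\ge4$ there are a bounded Lipschitz domain $\Omega\subset\mathbb R^d$, a field $f\in\mathcal D_\sigma$ and $q<\infty$ such that $A^{-1}f\notin L^q$. On this domain, $e^{-tA}\mathbb P$ induces no $C_0$-semigroup on $Y$. Moreover, for $q<p\le\infty$, no $R_\lambda$ is bounded on $\mathcal D_\sigma$ in the $L^p$ norm.

Together with [GS, S2], this shows that **(G) holds on all bounded Lipschitz domains in $\mathbb R^d$ if and only if $d\le3$.**

Subtracting the whole-space solution from $A^{-1}f$ gives an unbounded $H^1$ solution of the homogeneous Stokes system with smooth boundary data. So the weak maximum principle, proved for three-dimensional Lipschitz domains in [S1], fails for $d\ge4$.

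**Standard tools.** Fields are extended by zero, and $\delta(x)=\operatorname{dist}(x,\Omega^c)$. We use the following facts.

* On a bounded John domain $D$, the divergence has a right inverse from mean-zero $L^2$ functions to $H^1_0$. Its gradient bound depends only on the dimension and the John constant [ADM]. Hence $\Delta u=\nabla p$ in $D$ implies
$$\inf_c\|p-c\|_{L^2(D)}\le C\|\nabla u\|_{L^2(D)}.\tag{2}$$
* Stokes solutions obey the usual regularity estimates in the interior and near smooth parts of the boundary. On bounded or exterior Lipschitz domains, $\mathcal D_\sigma$ is dense in the solenoidal fields of $\dot H^1_0$ [G].
* On a bounded Lipschitz domain, $X$ consists of all continuous solenoidal fields vanishing on $\partial\Omega$. Each $g\in H\cap L^\infty$ is an a.e. limit of fields in $\mathcal D_\sigma$ bounded by $C\|g\|_\infty$ [AG, Lemma 6.3].

## 2. Duality

We adapt the duality idea of [BG] to arbitrary domains. For $g\in L^1_{\rm loc}(\Omega)$ put
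$$\|g\|_*=\sup\Big\{\Big|\int g\cdot f\Big|: f\in\mathcal D_\sigma,\ |f|\le1\Big\}.$$

**Lemma 1.** If $\|g\|_*<\infty$, then $\|g\|_*=\inf\{\|g+\nabla p\|_1:p\in W^{1,1}_{\rm loc}\}$. Thus $g$ defines a class $[g]\in Y$, and $Y\subset X'$ isometrically.

*Proof.* The inequality $\le$ is clear. By the Hahn–Banach and de Rham theorems, there is a measure $\mu=g+\nabla p$ of mass $\|g\|_*$, with $p\in BV_{\rm loc}$. Take a locally finite partition of unity $\chi_j\in C_c^\infty(\Omega)$ and mollifiers $\eta_j$. Put $h_j=\chi_jg-p\nabla\chi_j\in L^1$ and $\tilde p=\sum(\chi_jp)*\eta_j$. Then
$$g+\nabla\tilde p=\sum(\chi_j\mu)*\eta_j+\sum(h_j-h_j*\eta_j).$$
The first sum has norm at most $\|g\|_*$. The second is arbitrarily small for suitable $\eta_j$. ∎

**Lemma 2.** Let $\Omega$ be bounded. If (1) holds and each $R_\lambda$ is a compact operator on $X$, then (G) holds.

*Proof.* By Lemma 1, $Y$ is the closure of the image of $L^2$ in $X'$. By symmetry of $a_\lambda$, we have $R_\lambda'[g]=[R_\lambda g]$ for $g\in L^2$. So the operators $R'_\lambda|_Y$ form a compact pseudo-resolvent with norms at most $C/|\lambda|$.

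As $\lambda\to+\infty$, $\lambda R_\lambda g\to\mathbb Pg$ in $L^2$, and $[\mathbb Pg]=[g]$. Hence $\lambda R'_\lambda\to I$ strongly on $Y$. The pseudo-resolvent is therefore the resolvent of a densely defined operator, sectorial of angle $0$. An analytic semigroup with compact resolvent is compact. ∎

## 3. Proof of Theorem A

First let $\Omega$ be bounded, with complementary components $K_0,\dots,K_n$, where $K_0$ is unbounded. Let $10r_0$ be the least of their diameters and mutual distances. If $n=0$, then $r_0=\infty$.

Put $\mathcal S=\{\zeta\in C_c^\infty(\mathbb R^2):\operatorname{supp}\nabla\zeta\subset\Omega\}$, and let $\overline{\mathcal S}$ be its $H^2$ closure. Then $\mathcal D_\sigma=\nabla^\perp\mathcal S$ and $V=\nabla^\perp\overline{\mathcal S}$. Functions in $\overline{\mathcal S}$ are constant on each $K_j$ and vanish on $K_0$.

**Step 1: a local estimate.** Suppose $r_0\ge1$, and let $u=\nabla^\perp\psi\in V$ solve $-\Delta u+\nabla p=F$. We claim that, with absolute constants,
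$$\|u\|_{C^\gamma(B_1(x))}\le C\big(\|u\|_{H^1(B_5(x))}+\|F\|_{L^2(B_5(x))}\big).\tag{3}$$

Consider concentric balls $B_s\subset B_{3s}$ with $s\le1$. If $B_{2s}\subset\Omega$, let $\ell$ be the best affine approximation to $\psi$ on $B_{3s}\setminus B_s$. Otherwise $B_{2s}$ meets exactly one $K_j$, and we take $\ell=\psi|_{K_j}$. In this case every concentric circle of radius between $2s$ and $3s$ meets $K_j$. In both cases, Poincaré's inequality bounds $s^{-2}(\psi-\ell)$ and $s^{-1}\nabla(\psi-\ell)$ by $\nabla^2\psi$ in $L^2(B_{3s}\setminus B_s)$.

Test with $\nabla^\perp(\eta\,\overline{(\psi-\ell)})$, where $\eta\in C_c^\infty(B_{2s})$ equals $1$ on $B_s$. This gives
$$\int_{B_s}|\nabla u|^2\le C\int_{B_{3s}\setminus B_s}|\nabla u|^2+Cs^2\int_{B_{3s}}|F|^2.$$
Hole filling and Morrey's lemma prove (3).

If $n\ge1$, a rescaled form of (3) and the energy estimate give (1) for bounded $|\lambda|$. By scaling, it therefore suffices to treat $|\lambda|=1$ and $r_0\ge R$, where $R=R(n,\vartheta)$ is large.

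**Step 2: reformulation.** Let $f=\nabla^\perp\phi$ with $\phi\in\mathcal S$ and $|f|\le1$. Write $u=R_\lambda f=\nabla^\perp\psi$. Near each $K_j$, multiply $\phi-\phi|_{K_j}$ by a cutoff that vanishes for $\delta\le2$ and equals $1$ for $\delta\ge3$. Then mollify at scale $1$. This produces $\tilde\phi\in\mathcal S$ with
$$|\tilde\phi-\phi|+|\nabla\tilde\phi|+|\nabla^2\tilde\phi|\le C.$$
Put $w=\lambda\psi-\tilde\phi$ and $h=\lambda\psi-\phi-\Delta\psi$. Then
$$h=w-\lambda^{-1}\Delta w+g,\quad |g|\le C,\qquad \int h\,\Delta\zeta=0\quad(\zeta\in\overline{\mathcal S}).\tag{4}$$
In particular $h$ is harmonic in $\Omega$. Let $M=\sup_x\|w\|_{H^2(B_1(x))}<\infty$ and $c_j=w|_{K_j}$.

**Step 3: near the complement.** Fix $\varepsilon\in(0,1)$ and $x\in K_j$. For $R=R(\varepsilon)$ large there is a logarithmic cutoff $\eta\in C_c^\infty(B_R(x))$, equal to $1$ on $B_5(x)$, with
$$\sum_{k\in\mathbb Z^2}\sup_{B_1(k)}(|\nabla\eta|+|\nabla^2\eta|)^2\le\varepsilon^2.$$
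Use $\zeta=\eta^2\overline{(w-c_j)}$ in (4). For $J^2=\int\eta^2(|\Delta w|^2+|\nabla w|^2)$ we obtain
$$J^2\le C\varepsilon MJ+C\varepsilon^2M^2+CR(J+\varepsilon M).$$
So $J\le C(\varepsilon M+R)$. Since $w(x)=c_j$, interior estimates for $\Delta$ give $\|w-c_j\|_{H^2(B_4(x))}\le CJ$. By (4) and the mean value property, with $E=C(\varepsilon M+R)$,
$$\|h-c_j\|_{L^2(B_4(x))}\le E,\qquad |h-c_j|\le E\ \text{ where }1\le\operatorname{dist}(\cdot,K_j)\le3.\tag{5}$$

**Step 4: a maximum principle.** Choose an interval $I\subset(0,C_nE)$ at distance more than $E$ from every $\operatorname{Re}c_j$. Let $\Theta$ be smooth and nondecreasing, equal to $0$ to the left of $I$ and to $1$ to its right. Define $\zeta=\Theta(\operatorname{Re}h)$ where $\delta\ge1$, and $\zeta=\Theta(\operatorname{Re}c_j)$ within distance $3$ of $K_j$.

By (5) these definitions agree, and $\zeta\in\mathcal S$. Then (4) gives $\int_{\{\delta\ge1\}}\Theta'(\operatorname{Re}h)|\nabla\operatorname{Re}h|^2=0$, so $\zeta\equiv0$. The same argument applies to $-h$ and $\pm ih$. Hence $|c_j|\le C_nE$, and $|h|\le C_nE$ where $\delta\ge1$.

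With (5), this yields $\sup_x\|h\|_{L^2(B_1(x))}\le C_nE$. On $\mathbb R^2$ we have $w=\lambda(\lambda-\Delta)^{-1}(h-g)$, so $M\le C_{n,\vartheta}(\varepsilon M+R)$. Taking $\varepsilon$ small gives $M\le C_{n,\vartheta}$. Now (3), with $F=f-\lambda u$, proves (1).

By (3), $\psi\in C^{1,\gamma}$. The Poincaré inequality of Step 1 shows that $\nabla\psi=0$ on each $K_j$. Cutting off $\psi-\psi|_{K_j}$ and mollifying shows that $u\in X$. Also, (3) makes $R_\lambda$ compact on $X$. Lemma 2 gives (G).

**Step 5: unbounded domains.** Exhaust a simply connected $\Omega$ by simply connected domains $\Omega_k\Subset\Omega$. Their resolvent solutions converge to $R_\lambda f$ in $H^1$ and satisfy (1) uniformly. So $\lambda R_\lambda f$ is an $L^2$ limit of fields in $\mathcal D_\sigma$ bounded by $C\|f\|_\infty$. This proves (1) and, by symmetry, $\|\lambda R_\lambda g\|_*\le C\|g\|_*$ for $g\in L^2$. By Lemma 1 we obtain a pseudo-resolvent on $Y$.

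The bound on $M$ rescales to $|\lambda\psi-\phi|\le C|\lambda|^{-1/2}\|f\|_\infty$ on each $\Omega_k$. Hence
$$\|\lambda R_\lambda g-g\|_*\le C|\lambda|^{-1/2}\|\operatorname{curl}g\|_1\qquad(g\in C_c^\infty(\Omega)).$$
Thus $\lambda R_\lambda\to I$ strongly on $Y$, and (G) follows as in Lemma 2. ∎

## 4. An averaged estimate on all Lipschitz domains

**Proposition 3.** Let $\Omega\subset\mathbb R^d$ be any bounded Lipschitz domain, with chart radius $r_0$. Let $t=\min(r_0,|\lambda|^{-1/2})$. For $f\in\mathcal D_\sigma$ and $u=R_\lambda f$,
$$\sup_x\ t^{-d}\int_{B_t(x)}\big(|u|^2+t^2|\nabla u|^2\big)\le Ct^4\|f\|_\infty^2.$$

We first prove a compactness lemma.

**Lemma 4.** Let $\varphi_k\to\varphi$ be $L$-Lipschitz functions vanishing at $0$. Let $u_k\in H^1(B_1)$ be solenoidal, vanish below the graph of $\varphi_k$, and solve $\mu_ku_k-\nu_k\Delta u_k+\nabla p_k=f_k$ above it. Suppose that $f_k\to0$ in $L^2$, that $|\arg\mu_k|\le\vartheta$, and that $e_k=|\mu_k||u_k|^2+\nu_k|\nabla u_k|^2$ has integral at most $1$. In each of the following cases, a subsequence of $e_k$ converges in $L^1(B_{2c})$, where $c=c(d,L)>0$.

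(a) If $|\mu_k|=1$ and $\nu_k\downarrow0$, the limit is $|\nabla h|^2\mathbf 1_{\{x_d>\varphi\}}$, where $h$ is harmonic with zero Neumann data on the graph.

(b) If $\nu_k=1$ and $\mu_k\to0$, the limit is $|\nabla u|^2$, where $u$ is a no-slip Stokes solution above the graph.

The analogous statements without a boundary also hold.

*Proof.* Let $D_k=\{|x'|<4c,\ \varphi_k<x_d<1/2\}$, with limit $D$. Normalize $p_k$ to have mean zero on $D_k$, and extend it by zero. It is bounded in $L^2$. Pass to weak limits $u,p$, and let $\mu_k\to\mu$. For $0\le\eta\in C_c^\infty(B_{4c})$,
$$\int\eta(\mu_k|u_k|^2+\nu_k|\nabla u_k|^2)=\int p_k\bar u_k\cdot\nabla\eta-\nu_k\int\bar u_k\cdot(\nabla\eta\cdot\nabla)u_k+o(1).\tag{6}$$

In case (b), $u_k\to u$ strongly in $L^2$. The right side of (6) therefore tends to $\int\eta|\nabla u|^2$, which proves the claim.

In case (a), $\mu u=-\nabla p$ in $D$. Since $u$ is solenoidal across the graph, $p$ is harmonic with zero Neumann data. Solve $\operatorname{div}v_k=\bar p_k$ with $v_k$ bounded in $H^1_0(D_k)$. A subsequence converges in $L^2$ to some $v\in H^1_0(D)$ with $\operatorname{div}v=\bar p$. Then
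$$\int|p_k|^2=\mu_k\int u_k\cdot v_k+o(1)\to\mu\int u\cdot v=\int|p|^2.$$
So $p_k\to p$ strongly, and the right side of (6) tends to $\int p\,\bar u\cdot\nabla\eta=\mu\int\eta|u|^2$. Hence $\int\eta(\mu_k|u_k-u|^2+\nu_k|\nabla u_k|^2)\to0$. The sector condition finishes the proof. ∎

*Proof of Proposition 3.* The energy estimate covers bounded $|\lambda|$. Otherwise, rescale so that $|\lambda|=1$ and $r_0$ is large. Write $e(v)=|v|^2+|\nabla v|^2$.

**Step 1: two decay estimates.** There is $\alpha>0$ such that the limit $e$ in Lemma 4(a) satisfies, for small $\tau$,
$$\int_{B_\tau}e\le C\tau^{d-2+3\alpha},\qquad\int_{B_c\cap\{x_d<\varphi+\tau\}}e\le C\tau.$$
The first bound is De Giorgi's theorem, after flattening and reflection. For the second, following Savaré [Sa], compare the energy minimizer $h$ with $h(x+\tau\eta(x)e_d)$, where $0\le\eta\in C_c^\infty(B_{2c})$ equals $1$ on $B_{3c/2}$. This change of variables distorts the energy by a factor $1+O(\tau)$ and omits the layer in question.

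Fix $\tau$ small. Let $v\in V$ solve the homogeneous resolvent equation in $\Omega\cap B_r(y)$, where $y\in\partial\Omega$ and $R_0(\tau)\le r\le r_0$. Lemma 4(a) and a contradiction argument give
$$\int_{B_{\tau r}(y)}e(v)\le\tau^{d-2+2\alpha}\int_{B_r(y)}e(v),\qquad \int_{B_{cr}(y)\cap\{\delta<\tau r\}}e(v)\le C\tau\int_{B_r(y)}e(v),$$
with $C$ independent of $\tau$. The first bound also holds for interior balls. Summing the second over a net of boundary points bounds the energy in $B_s(x)\cap\{\delta<\tau r\}$ by $\tau^{1-\alpha}$ times the energy in $B_{s+2r}(x)\cap\{\delta<r\}$.

Iterate both bounds. For homogeneous solutions in $\Omega\cap B_R(x)$ and $1\le s\le R\le r_0$, we get
$$\int_{B_1(x)}e(v)\le CR^{2-d-2\alpha}\int_{B_R(x)}e(v),\tag{7}$$
$$\int_{B_{R/2}(x)\cap\{\delta<s\}}e(v)\le C(s/R)^{1-\alpha}\int_{B_R(x)}e(v).\tag{8}$$
These extend to $R\le 2\operatorname{diam}\Omega$, because $\operatorname{diam}\Omega/r_0$ is scale invariant.

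**Step 2: summability along the boundary.** Let $\ell$ be a functional with $|\ell(z)|\le\|z\|_{H^1(B_1(x))}$, and let $v\in V$ solve $a_\lambda(v,\cdot)=\ell$. Let $z\in V$ solve
$$a_\lambda(z,\phi)=\int_{B_R(x)^c}(\bar v\cdot\phi+\nabla\bar v:\nabla\phi)\qquad(\phi\in V).$$
Then $\int_{B_R(x)^c}e(v)=\ell(z)$. Applying (7) and the energy estimate to $z$ gives
$$\int_{B_R(x)^c}e(v)\le CR^{2-d-2\alpha}.$$

Cover $\Omega\cap\{\delta\le1\}$ by uniformly Lipschitz patches $Q_k\subset\Omega$, of size comparable to $1$ and with bounded overlap. At most $CR^{d-1}$ of them are at distance about $R$ from $x$. By (8) and the Cauchy–Schwarz inequality, these contribute at most
$$CR^{(d-1)/2}\,R^{(\alpha-1)/2}\,R^{(2-d-2\alpha)/2}=CR^{-\alpha/2}$$
to $\sum_k\|v\|_{H^1(Q_k)}$. Summing over dyadic $R$ yields
$$\sum_k\|v\|_{H^1(Q_k)}\le C.\tag{9}$$

**Step 3: a corrector in the boundary layer.** Let $|f|\le1$ and $U=(\lambda-\Delta)^{-1}f$ on $\mathbb R^d$. Then $\operatorname{div}U=0$ and $|U|+|\nabla U|\le C$. Take $\chi\in C_c^\infty(\Omega)$ with $\chi=1$ on $\{\delta\ge1\}$ and $|\chi|+|\nabla\chi|\le C$. Since $\lambda U=f+\Delta U$,
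$$\lambda\operatorname{div}(\chi U)=\operatorname{div}b,\qquad b_j=(\chi-1)f_j+\sum_i(\partial_jU_i-\partial_iU_j)\partial_i\chi.$$
Here $b\in C_c^\infty(\Omega)$ is supported in $\{\delta\le1\}$, and $|b|+|\operatorname{div}b|\le C$.

Let $\zeta_k$ be a partition of unity for the patches, with bounded gradients. Each $\operatorname{div}(\zeta_kb)$ is bounded and has mean zero on $Q_k$. Solve $\lambda\operatorname{div}z_k=\operatorname{div}(\zeta_kb)$ with $\|z_k\|_{H^1_0(Q_k)}\le C$.

The field $\tilde U=\chi U-\sum z_k$ lies in $V$ and is bounded in $H^1$ on unit balls. It equals $U$ in $\Omega\setminus\bigcup Q_k$. By (9),
$$|\ell(u-\tilde U)|=|a_\lambda(u-\tilde U,v)|=|a_\lambda(U-\tilde U,v)|\le C.$$
Taking the supremum over $\ell$ gives $\|u\|_{H^1(B_1(x))}\le C$. ∎

## 5. Proof of Theorem B

It remains to control the scales below $t$. The test field in the next proof is modelled on the three-dimensional argument of Maz'ya and Plamenevskii; see [KMR, Chapter 5].

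**Lemma 5.** Let $\Gamma\subset\mathbb R^d$ be the epigraph of an $L$-Lipschitz, positively $1$-homogeneous function. There are $\sigma_0\in(0,1/2)$ and $C$, depending only on $d$ and $L$, such that every no-slip $H^1$ Stokes solution in $\Gamma\cap B_1$ satisfies
$$\int_{B_r}|\nabla u|^2\le Cr^{d-2+2\sigma_0}\int_{B_1}|\nabla u|^2\qquad(0<r<1).$$

*Proof.* Cut off solenoidal fields in $\Gamma\cap\{1/2<|x|<1\}$, correcting the divergence there, and denote the result by a tilde. For solenoidal $v\in\dot H^1_0(\Gamma)$ we have $\int\nabla u:\nabla\tilde v=0$. Therefore $\int\nabla\tilde u:\nabla v=\int F:\nabla v$, where $F$ is supported in the annulus and $\|F\|_2\le C\|\nabla u\|_2$. By density, it suffices to prove
$$\int|\nabla w|^2|x|^{2-d-2\sigma_0}\le C\int|F|^2|x|^{2-d-2\sigma_0}\tag{10}$$
for the energy solution $w$ with datum $F\in C_c^\infty(\mathbb R^d\setminus\{0\})$.

Put $n=d-1$ and $\Sigma=\Gamma\cap S^n$. Let $z=\sigma+i\xi$ with $(1-n)/2\le\sigma\le1/2$, and let $z^*=1-n-z$. Write $U\in H^1_0(\Sigma;\mathbb C^d)$ as $U(\omega)=a\omega+b$, with $b$ tangential. The field $r^zU$ is solenoidal exactly when
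$$(n+z)a+\operatorname{div}_Sb=0.\tag{11}$$
Call this space $H_z$. With $\nabla_S$ acting on Cartesian components, define
$$\mathfrak b_z(U,W)=\int_\Sigma\nabla_SU:\nabla_SW+zz^*\,U\cdot W.$$
By (11), the map
$$U\mapsto W=\bar U+\frac{n-1+2\sigma}{1-z}\,\bar a\,\omega$$
is a bijection $H_z\to H_{z^*}$. It and its inverse are uniformly bounded in $L^2$ and in $H^1$.

Integration by parts and (11) give
$$\mathfrak b_z(U,\bar a\omega)=\int|\nabla_Sa|^2+2\bar a\operatorname{div}_Sb+(n+zz^*)|a|^2=\|\nabla_Sa\|^2-(n+z)(1+z)\|a\|^2.$$
Consequently
$$\operatorname{Re}\frac{\mathfrak b_z(U,\bar a\omega)}{1-z}=\frac{(1-\sigma)\big[\|\nabla_Sa\|^2-(n+\sigma)(1+\sigma)\|a\|^2\big]+(n+\sigma+2)\xi^2\|a\|^2}{|1-z|^2}.$$
By (11), $a$ has mean zero on $S^n$, so $\|\nabla_Sa\|^2\ge n\|a\|^2$. The last expression is therefore at least $-C\sigma_+\|a\|^2$. Also $\operatorname{Re}zz^*=\xi^2-\sigma(n-1+\sigma)$.

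The complement of $\Sigma$ contains a fixed cap, so Poincaré's inequality holds on $\Sigma$. For small $\sigma_0>0$ and $\sigma\le\sigma_0$, we conclude that
$$\operatorname{Re}\mathfrak b_z(U,W)\ge c\big(\|U\|_{H^1}^2+\xi^2\|U\|^2\big).\tag{12}$$

By the Lax–Milgram lemma, there is a unique $U_z\in H_z$ with
$$\mathfrak b_z(U_z,W)=\int_\Gamma F:\nabla(r^{z^*}W)\,dx\qquad(W\in H_{z^*}).$$
Multiplying the radial component by $n/(n+z)$ or by $n/(1-z)$ parametrizes $H_z$ or $H_{z^*}$ holomorphically by the fixed space $H_0$. Hence $U_z$ is holomorphic. By (12) it decays rapidly as $|\xi|\to\infty$.

So $\frac1{2\pi i}\int_{\operatorname{Re}z=\sigma}r^zU_z\,dz$ is independent of $\sigma\in[(1-n)/2,\sigma_0]$. On the left line $z^*=\bar z$, and Parseval's identity for the Mellin transform identifies the integral with $w$. On the right line, Parseval's identity and (12) give (10). ∎

*Proof of Theorem B.* Fix a boundary point $x=(y,\varphi(y))$ in one of finitely many charts. Write $g_r(x')=(g(y+rx')-g(y))/r$. For convex $g$ this is nondecreasing in $r$. Hence
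$$\kappa(r)=\sum_{i=1}^2\int_{|x'|<1}\big((\varphi_i)_r-(\varphi_i)_{r/2}\big)\ge0$$
satisfies $\sum_j\kappa(\tau^jt)\le C$ for $\tau\le1/2$, uniformly in $x$ and $t$.

Suppose $r\to0$ and $\kappa(r)\to0$ along a sequence, with $x$ allowed to vary. Limits of $(\varphi_1)_r$ and $(\varphi_2)_r$ are convex and satisfy $g(x')=2g(x'/2)$, so they are homogeneous. Limits of $(\varphi_3)_r$ are linear. Thus the limiting domain is a cone.

For $u=R_\lambda f$ put
$$\Psi(r)=r^{2-d}\int_{B_r(x)}|\nabla u|^2+\varepsilon^{-1}r^4\|f\|_\infty^2.$$
Choose $\tau$ small and then $\varepsilon$ small. Lemmas 4(b) and 5 show, by contradiction, that $\Psi(\tau r)\le\tau^{\sigma_0}\Psi(r)$ whenever $r\le\varepsilon t$ and $\kappa(r)\le\varepsilon$. Only boundedly many scales $r=\tau^jt$ violate these conditions, and at those scales $\Psi(\tau r)\le\tau^{2-d}\Psi(r)$. Proposition 3 now gives
$$\Psi(r)\le C(r/t)^{\sigma_0}t^4\|f\|_\infty^2\qquad(r\le t).$$
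Combine this with Poincaré's inequality, Proposition 3 and interior estimates. With $\delta_t=\min(\delta,t)$, we get
$$|u|+\delta_t|\nabla u|\le C(\delta_t/t)^{\sigma_0/2}\,t^2\|f\|_\infty .$$
This proves (1). It also shows that $u\in X$ and bounds its Hölder norm, so $R_\lambda$ is compact on $X$. Lemma 2 gives (G). ∎

## 6. Thin obstacles

The proof of Theorem C occupies the rest of the paper, and all fields are now real. Section 7 builds an obstacle in $\mathbb R^{d-1}$ that amplifies a uniform flow, in the manner of a hydraulic press. Section 8 stacks vertical copies of it into a Lipschitz graph. Both steps rely on the fact that thin obstacles barely affect a nearly constant flow.

In this section the dimension is $n\ge3$. A *flow past $K$* is a solenoidal $H^1$ field that vanishes on $K$ and solves the homogeneous Stokes system off $K$. Here $K$ is the closure of an open set with Lipschitz boundary. Write $Z^\theta$ for the closed $\theta$-neighbourhood of $Z$, $\operatorname{cap}$ for the $H^1$ capacity, and $\langle\cdot\rangle_B$ for the mean over $B$.

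Call $K$ *$\omega$-thin in $B_1$* if there are a hyperplane $\Pi\ni0$, a compact set $Z\subset\Pi$ and $\theta\le1/100$ such that:

* $K\cap B_1\subset Z^\theta$ and $\operatorname{cap}(Z^{10\theta})\le\omega^2$;
* $B_1\setminus K$ contains a ball of radius $1/10$ centred on $\Pi$.

For other balls, rescale.

**Lemma 6.** If $u$ is a flow in $B_1$ past an $\omega$-thin set, there is an obstacle-free Stokes solution $h$ in $B_{3/4}$ with $\|u-h\|_{L^1(B_{3/4})}\le C\omega\|\nabla u\|_{L^2(B_1)}$.

*Proof.* Apply (2) to the two components of $B_1\setminus\Pi^\theta$ and to the ball joining them. After normalizing $p$, this gives $\|p\|_{L^2(B_1\setminus\Pi^\theta)}\le C\|\nabla u\|_2$.

If $x\in B_{3/4}\setminus Z^{10\theta}$, the ball $B_{5\theta}(x)$ misses $K$, and a fixed fraction of it lies outside $\Pi^\theta$. Applying (2) on a cover by such balls with bounded overlap gives $\|p\|_{L^2(B_{3/4}\setminus Z^{10\theta})}\le C\|\nabla u\|_2$.

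Choose $\chi\in C_c^\infty$ equal to $1$ near $Z^{10\theta}$, with $\|\chi\|_{H^1}\le2\omega$. In $B_{3/4}$,
$$\Delta u-\nabla((1-\chi)p)=\operatorname{div}(\chi\nabla u)-(\nabla u-pI)\nabla\chi.$$
Both $\chi\nabla u$ and $(\nabla u-pI)\nabla\chi$ have $L^1$ norm at most $C\omega\|\nabla u\|_2$. The Stokes fundamental solution and its gradient are locally integrable. Subtracting the corresponding potentials from $u$ gives $h$. ∎

Call $u$ *$(a,\varepsilon)$-flat* on a ball $B$ of radius $r$ if
$$\langle|u-a|\rangle_B\le\varepsilon|a|,\qquad r^2\langle|\nabla u|^2\rangle_B\le E^2|a|^2.$$
Here $a\ne0$ is a vector and $E$ is a large dimensional constant.

Call a shell $\{r<|x-y|<2r\}$ *simple* if in it $K$ is a round cylinder, or a round cone of small aperture, around a ray from $y$, lying within $r/10$ of that ray. The shell minus $K$ is then a John domain with a dimensional constant, as one sees by moving away from the ray.

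**Lemma 7.** There are dimensional constants $\tau\le1/100$, $E$, $c_0$, $\varepsilon_0$ with the following property. Let $\varepsilon\le\varepsilon_0$, and let $u$ be an $(a,\varepsilon)$-flat flow in $B_1$ past a $c_0\varepsilon$-thin set. Suppose $|y|\le1/4$ and $\{\tau<|x-y|<2\tau\}$ is simple. Then $u$ is $(a',\varepsilon/2)$-flat on $B_\tau(y)$, with $|a'-a|\le C\varepsilon|a|$.

*Proof.* Let $|a|=1$. We choose $c_0$ last, so that Lemma 6 gives $\|u-h\|_{L^1}\le\tau^{n+1}\varepsilon$. Since $h$ is biharmonic, $\|h-a\|_{C^1(B_{1/2})}\le C\varepsilon$. Put $a'=h(y)$ and $B=B_{2\tau}(y)$. Then $|a'|\ge1/2$ and $\langle|u-a'|\rangle_B\le C\tau\varepsilon$. Fixing $\tau$ small gives the first flatness condition.

Let $G^2=\tau^2\langle|\nabla u|^2\rangle_B\le C_\tau E^2$. Test with $\eta u$, where $\eta\in C_c^\infty(B)$ equals $1$ on $B_\tau(y)$. Use (2) in the shell and then Nash's inequality:
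$$\tau^2\langle|\nabla u|^2\rangle_{B_\tau(y)}\le CG\langle|u|^2\rangle_B^{1/2}\le CG\big(1+G^{n/(n+2)}\big).$$
This is at most $E^2/4$ for every sufficiently large $E$. ∎

## 7. A hydraulic amplifier

Let $m\ge3$ and let $K\subset\mathbb R^m$ be compact. Let $\dot V_K$ be the closure of $\mathcal D_\sigma(\mathbb R^m\setminus K)$ in $\dot H^1$. Fix a unit vector $e$. Let $U_K$ minimize $\|\nabla U\|_2$ over $U_*+\dot V_K$, where $U_*$ is any smooth solenoidal field equal to $0$ near $K$ and to $e$ near infinity. This is the Stokes flow past $K$ with velocity $e$ at infinity.

**Proposition 8.** For every $\Lambda$ there are a compact set $K\subset B_1$ with smooth boundary and a point $y_0\in B_1\setminus K$ such that $|U_K(y_0)|>\Lambda$.

*Proof.* It suffices to find any compact $K$ with $\sup|U_K|>\Lambda$. Indeed, if smooth compact sets $K_i$ decrease to $K$, then $U_{K_i}\to U_K$ in energy and locally uniformly off $K$. We may then rescale.

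We choose small parameters $\eta,\varepsilon,b,\theta,\kappa$ in this order, with $\theta\le b$, and finally a large integer $k$.

**Step 1: a thin tree.** Work in the $(x_1,x_2)$-plane. The node $0$ has generation $0$ and incoming edge $[-3e_1,0]$. From each node of generation $j$ issue two edges of length $\tau^j/4$, at angles $\pm\pi/4$ to the incoming direction. They end at nodes of generation $j+1$. The closure of the infinite tree has finite length, so it has zero capacity in $\mathbb R^m$.

Let $T$ be the union of:

* the $\theta\tau^j$-neighbourhoods of the edges ending in generation $j$, for $0\le j\le k$;
* closed balls of radius $b\tau^k$ around the $2^k$ nodes of generation $k$, which we call leaves;
* the root ball $\bar B_b(-3e_1)$.

Locally $T$ is star-shaped with respect to a ball, so its boundary is Lipschitz. Put $u_0=U_T$, with pressure $p_0$ and $S=\nabla u_0-p_0I$. Since $T\subset B_4$, we have $\|\nabla u_0\|_2\le C$.

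The *cell* of a node $x$ of generation $j$ is $B_{\tau^j}(x)$. The shell around each cell is simple. For small $b$, self-similarity shows that $T$ is $c_0\varepsilon$-thin in every cell of generation less than $k$.

By Lemma 6, every weak limit of $u_0$ as $b\to0$ is an entire Stokes solution in $e+\dot H^1$, and so equals $e$. Hence, for small $b$, the flow $u_0$ is $(e,\varepsilon)$-flat on $B_1$, uniformly in $k$ and $\theta$.

Iterating Lemma 7 shows that $u_0$ is $(a_x,\varepsilon)$-flat on the cell of each leaf $x$, where
$$(1-C\varepsilon)^k\le|a_x|\le(1+C\varepsilon)^k.$$
Sibling leaves have perpendicular incoming edges, and their vectors $a_x$ differ by a relative error $C\varepsilon$. So for at least half of the leaves, $a_x$ makes an angle of at least $\pi/6$ with the line of the incoming edge. Call these leaves *good*.

**Step 2: the pressure at the leaves.** For a leaf $x$, let $v=|a_x|^{-1}u_0(x+\tau^k\cdot)$ and $a=a_x/|a_x|$. We claim that $v(b\,\cdot)$ is arbitrarily close to the classical Stokes flow past the unit ball with velocity $a$ at infinity, if $\varepsilon$, $b$ and then $\theta$ are small, independently of $k$. Closeness is in $C^2$ on $\{1\le|y|\le2\}$, outside the cone of half-angle $\pi/12$ around the incoming edge.

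To see this, first let $\theta\to0$. By Lemma 6, weak limits $v$ are flows in $B_1$ past $\bar B_b$ alone. Let $h$ be the obstacle-free solution with the same values on $\partial B_1$. Then $v-h$ minimizes the energy among solenoidal fields in $H^1_0(B_1)$ that equal $-h$ on $B_b$. A solenoidal cutoff of $h$ gives $\|\nabla(v-h)\|_2^2\le Cb^{m-2}$.

So $(v-h)(b\,\cdot)$ is bounded in $\dot H^1$, and $|h(0)-a|\le C\varepsilon+o(1)$ as $b\to0$. Uniqueness for the exterior problem identifies the limit as $b,\varepsilon\to0$. Boundary regularity gives convergence in $C^2$, proving the claim.

The classical flow has pressure $-\frac{m(m-2)}{m-1}\,a\cdot y/|y|^m$. Its velocity gradient vanishes at the poles $\pm a$, by axial symmetry, no-slip and incompressibility. The pressures at these poles differ by at least $3$.

Normalize $p_0$ to vanish at $y_*=-(3+b)e_1$. On the ball of each good leaf, one pole then has pressure $P_x$ with $|P_x|\ge|a_x|/(b\tau^k)$. Let $\nu$ be the outer normal of $T$. On the open cap of radius $r=\kappa\tau^k$ around that pole,
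$$|S\nu+P_x\nu|\le\eta|P_x|.$$

We also have $|P_x|\le C_b\tau^{-km}$. To see this, integrate $|\nabla p_0|\le C\operatorname{dist}(\cdot,T)^{-1-m/2}$ from $x+2b\tau^ke_m$ in the direction $e_m$, and then along a path to $y_*$, near which $S$ is bounded by $C_b$.

By the pigeonhole principle, there are a number $P$ and caps $D_1,\dots,D_N$ of this kind such that
$$|S\nu+P\nu|\le3\eta|P|\ \text{ on }D_j,\qquad N\ge c_{\eta,b}\frac{2^k}k,\qquad|P|\ge(1-C\varepsilon)^k\tau^{-k}.\tag{13}$$
Define $\rho$ by $\rho^m=Nr^m$. Then $\rho\to0$ as $k\to\infty$. Let $D_0$ be the open cap of radius $\rho$ around $y_*$ on the root ball. For large $k$, we have $|S|\le C_b\le\eta|P|$ on $D_0$.

**Step 3: hollowing the tree.** Let $K=\partial T\setminus\bigcup_{j=0}^ND_j$. Then $U_K=u_0+w$, where $w\in\dot V_K$ represents the functional
$$\ell(v)=-\int\nabla u_0:\nabla v=\sum_{j=0}^N\int_{D_j}S\nu\cdot v.$$
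Put $Q(v)=\int_{D_0}v\cdot\nu=-\sum_{j\ge1}\int_{D_j}v\cdot\nu$. Each $v\in\dot V_K$ vanishes on a spherical ring around each cap. So the trace, Poincaré and Cauchy–Schwarz inequalities give
$$\sum_{j=0}^N\int_{D_j}|v|\le C\big(\rho^{m/2}+N^{1/2}r^{m/2}\big)\|\nabla v\|_2.$$
By (13),
$$|\ell(v)-PQ(v)|\le C_m\eta|P|\rho^{m/2}\|\nabla v\|_2.\tag{14}$$

**Step 4: a circulating test field.** We construct $z\in\dot V_K$ with
$$Q(z)=1,\qquad\|\nabla z\|_2\le C_m\rho^{-m/2}.\tag{15}$$
Take two substantially overlapping balls of radii comparable to $s$, each carrying a standard bump of mass one. The difference of the bumps is the divergence of a smooth field supported in their union, whose gradient has $L^2$ norm at most $Cs^{-m/2}$. Summing these fields along a closed chain of balls gives a solenoidal field with unit flux along the chain.

For each $j\ge1$, take a chain that leaves $T$ through $D_0$, runs above the edges to the $j$th selected leaf, enters through $D_j$, and returns inside the edges. On both sides of $D_j$, let the radii grow geometrically from order $r$ to order $b\tau^k$. At $D_0$, let them grow from order $\rho$ to order $b$. Along an edge ending in generation $i$, use at most $C_{b,\theta}$ balls, of radii between $c_{b,\theta}\tau^i$ and $\tau^i$. Use the same balls for all chains following that edge.

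Let $z$ be the average of the $N$ resulting fields. Then $Q(z)=1$. The parts near the caps contribute at most $C_m(\rho^{-m/2}+N^{-1/2}r^{-m/2})$ to $\|\nabla z\|_2$.

An edge $\mathsf e$ ending in generation $i$ carries $N_{\mathsf e}\le2^{k-i}$ chains, so $\sum_{\mathsf e}(N_{\mathsf e}/N)^2\le2^{k-i}/N$. The supports within one generation have bounded overlap. So the remaining parts contribute at most
$$C_{b,\theta}\sum_{i=0}^k\Big(\frac{2^{k-i}}{N\tau^{im}}\Big)^{1/2}\le C_{b,\theta}(N\tau^{km})^{-1/2}=C_{b,\theta}\,\kappa^{m/2}\rho^{-m/2}.$$
Taking $\kappa$ small proves (15).

**Step 5: amplification.** For $\eta$ small, depending only on $m$, (14) and (15) give $|\ell(z)|\ge|P|/2$. Hence $\|\nabla w\|_2\ge c|P|\rho^{m/2}$. Using (14) again,
$$\|\nabla w\|_2^2=\ell(w)\le|P||Q(w)|+\tfrac12\|\nabla w\|_2^2,$$
so $|Q(w)|\ge c|P|\rho^m$. Since $u_0=0$ on $D_0$,
$$\sup_{D_0}|U_K|\ge c|P|\rho\ge c\kappa(1-C\varepsilon)^k\big(c_{\eta,b}2^k/k\big)^{1/m}.$$
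We take $\varepsilon$ so small that $(1-C\varepsilon)2^{1/m}>1$. Then the right side tends to infinity with $k$. ∎

## 8. Proof of Theorem C

Let $m=d-1\ge3$, and write $x=(x',x_d)$ and $u=(u',u_d)$. We use domains
$$\{|x'|<2,\ \varphi(x')<x_d<3\},$$
starting from $\Omega_0$, where $\varphi=0$.

Choose $f\in\mathcal D_\sigma(\Omega_0\cap\{|x'|>1\})$ with $(A_{\Omega_0}^{-1}f)(e_d)\ne0$. Such an $f$ exists. Otherwise the columns of the Green matrix with pole $e_d$ would be curl-free where $|x'|>1$. By analyticity they would be curl-free everywhere off the pole, contradicting their singularity. In each domain below, $u$ denotes the stationary solution with this force.

A *$(\beta,M)$-platform of size $s$ and amplitude $a>0$* is a column in the domain, disjoint from $\operatorname{supp}f$, with the following properties in coordinates obtained by translating and dividing lengths by $s$:

* the column is $C_\beta=\{|x'|<\beta,\ 0<x_d<2\}$, and its bottom lies in the boundary;
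* $|u(e_d)|=a$ and $\|\nabla u\|_{L^2(C_\beta)}\le Ma$.

Regularity at a flat boundary gives $\|u\|_{C^2}\le C_{\beta,M}\,a$ on $\{|x'|\le3\beta/4,\ 0\le x_d\le7/4\}$. The next three lemmas use these normalized coordinates.

To *build a tower* of height $t$ over a compact set $Z\subset\mathbb R^m$ means to add $(t-L\operatorname{dist}(x',Z))_+$ to $\varphi$. This function will always be supported in the bottom disc of a platform, where $\varphi$ is constant. So the operation preserves the Lipschitz bound $L$.

**Lemma 9.** Let $|y'|\le\beta/2$ and $\rho\le\beta/10$. Remove from the domain a subset of $\{|x'-y'|\le\rho,\ 0\le x_d\le3/2\}$, leaving a Lipschitz domain. Then the new solution $\tilde u$ satisfies
$$\|\nabla(\tilde u-u)\|_{L^2(\mathbb R^d)}\le C_{\beta,M}\,a\,\rho^{(m-2)/2}.$$

*Proof.* Translate so that $y'=0$. Put $\hat x=(x',0)$ and
$$g'=\int_0^1t^{m-2}u'(tx',x_d)\,dt,\qquad g_d=\int_0^1t^{m-1}u_d(tx',x_d)\,dt,\qquad\Psi_{ij}=\hat x_jg_i-\hat x_ig_j.$$
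Then $\operatorname{div}g=0$ and $\sum_j\partial_j\Psi_{ij}=u_i$. Also $|\Psi|\le Ca|x'|$, and $\Psi=0$ on the bottom.

Let $\chi=\chi_1(x'/\rho)\chi_2(x_d)$ equal $1$ on the stated tube and vanish where $|x'|\ge2\rho$ or $x_d\ge7/4$. The field $v_i=\sum_j\partial_j(\chi\Psi_{ij})$ is solenoidal, vanishes on the bottom, and equals $u$ on the tube. It satisfies $|\nabla v|\le Ca/\rho$, and its support has volume $O(\rho^m)$.

So $u-v$ belongs to the new space $V$. Since $\tilde u$ is the energy projection of $u$ onto that space, $\|\nabla(\tilde u-u)\|_2\le\|\nabla v\|_2$. ∎

**Lemma 10 (resetting the constants).** There are $\beta_0,M_0$, depending only on $d$, with the following property. Given $\beta,M$, let $\rho$ be sufficiently small and then $L$ sufficiently large. On a $(\beta,M)$-platform of amplitude $a$, build the tower of height $1-\rho$ over $\{|x'|\le\beta_0\rho\}$. Its top carries a $(\beta_0,M_0)$-platform of size $\rho$ and amplitude at least $a/2$.

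*Proof.* Fix a small dimensional constant $\varepsilon_*$. Let $s_0=s_0(\beta,M)$ be small. Put $r_j=2\rho\tau^{-j}$, and choose $J$ with $\tau s_0<r_J\le s_0$. The $C^2$ bound, Lemma 9 and Sobolev's inequality show that $\tilde u$ is $(u(e_d),\varepsilon_*)$-flat on $B_{r_J}(e_d)$.

In $B_{r_j}(e_d)$, the tower lies within $\theta_jr_j$ of the axis, where $\theta_j=\beta_0\tau^j+1/L$. The $10\theta$-neighbourhood of a segment of length $2$ has capacity at most $C\theta^{d-3}\le C\theta$. So the tower is $\omega_j$-thin in this ball, with $\omega_j=C\theta_j^{1/2}$. The shells $\{r_j<|x-e_d|<2r_j\}$ are simple.

Apply Lemma 7 from $j=J$ down to $j=1$, with
$$\varepsilon_J=\varepsilon_*+\omega_J/c_0,\qquad\varepsilon_{j-1}=\varepsilon_j/2+\omega_{j-1}/c_0.$$
Then
$$\sum_j\varepsilon_j\le C\big(\varepsilon_*+\beta_0^{1/2}+(J+1)L^{-1/2}\big),$$
which is small when $\varepsilon_*,\beta_0$ are small dimensional constants and $L$ is large. Thus $\tilde u$ is flat on $B_{2\rho}(e_d)$, with small error, about a vector within $a/4$ of $u(e_d)$.

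The ball $B_\rho(e_d)$ is free of obstacles, so interior estimates give $|\tilde u(e_d)|\ge a/2$. The new column $\{|x'|<\beta_0\rho,\ |x_d-1|<\rho\}$ lies in $B_{2\rho}(e_d)$, so flatness also gives the dimensional bound $M_0$. ∎

**Lemma 11 (amplification).** There are $\beta_1,M_1,L_1,c_1$, depending only on $d$, with the following property for every $L\ge L_1$. Inside any $(\beta_0,M_0)$-platform of amplitude $a$ one can build a tower so that the column then contains a $(\beta_1,M_1)$-platform of size in $[c_1,1]$ and amplitude at least $4a$.

*Proof.* Let $a=1$. On $\{|x'|\le\beta_0/4,\ 0\le x_d\le1\}$ we have $\sup|u'|\ge c(d)>0$. Otherwise a $C^1$ limit would have $u'=0$ there. Then $\partial_du_d=0$, and no-slip gives $u_d=0$, contradicting $|u(e_d)|=1$.

So there are $|y'|\le\beta_0/4$ and a weight $0\le\zeta\in C_c^\infty(c_1,1)$, with $\int\zeta=1$ and $\|\zeta\|_{C^2}\le C(d)$, such that
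$$b=\int u'(y',t)\zeta(t)\,dt\quad\text{satisfies}\quad|b|\ge c_1=c_1(d)>0.$$
Take $K,y_0$ from Proposition 8 with $\Lambda=5/c_1$, and rotate the horizontal coordinates so that $b=|b|e$. Build the tower of height $1$ over $y'+\varepsilon K$, with $L\ge\varepsilon^{-2}$. Put
$$W_\varepsilon(y)=\int(\tilde u-u)'(y'+\varepsilon y,t)\,\zeta(t)\,dt\qquad(y\in\mathbb R^m).$$
By Lemma 9, $W_\varepsilon$ is bounded in $\dot H^1(\mathbb R^m)$. So are the analogous integrals of any component of $\tilde u-u$ against $\zeta'$ or $\zeta''$.

Let $\varepsilon\to0$ along any sequence, allowing the platform and $L$ to vary, and assume that $b$ converges. Three facts identify the weak limit of $W_\varepsilon$.

1. We have $\operatorname{div}W_\varepsilon=\varepsilon\int(\tilde u-u)_d\,\zeta'\,dt\to0$.
2. On $K$, we have $W_\varepsilon\to-b$.
3. For $\phi\in\mathcal D_\sigma(\mathbb R^m\setminus K)$, the field $(\phi((x'-y')/\varepsilon)\zeta(x_d),0)$ is eventually a test field in both domains. Hence $\int\nabla W_\varepsilon:\nabla\phi=O(\varepsilon^2)$.

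By uniqueness, $W_\varepsilon+b\rightharpoonup|b|U_K$.

Fix a small ball $B_*\Subset B_1\setminus K$ around $y_0$ with $|\langle U_K\rangle_{B_*}|>\Lambda$. Since the sequence was arbitrary, we may fix $\varepsilon$, depending only on $d$, so that there are always $y\in B_*$ and $t\in(c_1,1)$ with $|\tilde u(y'+\varepsilon y,t)|\ge4$.

Take the column of height $2t$ centred over $y'+\varepsilon y$, with radius $\frac\varepsilon2\operatorname{dist}(B_*,K)$. For small $\varepsilon$ it misses the tower and lies in the old column. Its energy is bounded by Lemma 9. After narrowing it to radius $\beta_1t$, it is the required platform of size $t$. ∎

**The domain.** Decrease $\beta_1$ and increase $M_1$ so that $\Omega_0$ has a $(\beta_1,M_1)$-platform of size $1$ and amplitude $a_0>0$. Fix $\rho$ small and then $L\ge\max(L_1,1/\rho)$ large, as in Lemma 10 for $(\beta_1,M_1)$.

Apply Lemmas 10 and 11 alternately. We obtain domains $\Omega_k$, solutions $u_k$, and nested $(\beta_1,M_1)$-platforms with sizes and amplitudes
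$$s_k\ge(c_1\rho)^k,\qquad a_k\ge2^ka_0.$$
The graph functions increase to an $L$-Lipschitz function $\varphi$, supported in $\{|x'|\le1\}$, with $0\le\varphi\le2$. Let $\Omega$ be the corresponding bounded Lipschitz domain. Then $f\in\mathcal D_\sigma(\Omega)$. Put $u=A^{-1}f$.

In the coordinates of the $k$th platform, everything removed later lies in $\{|x'|\le2\rho,\ 0\le x_d\le1+\rho\}$. Lemma 9 and Sobolev's inequality give, in those coordinates,
$$\|u-u_k\|_{L^{2d/(d-2)}}\le Ca_k\rho^{1/2},$$
with $C$ independent of $k$ and $\rho$. Also $|u_k|\ge a_k/2$ on a ball around $e_d$ whose radius depends only on $\beta_1$ and $M_1$. If $\rho$ was chosen small enough, the mean of $|u|$ on this ball is at least $a_k/4$. In the original coordinates,
$$\|u\|_{L^q(\Omega)}\ge c\,2^k(c_1\rho)^{kd/q}\qquad\text{for all }k.$$
So $u\notin L^q$ for some $q\in(2,\infty)$.

**Failure of generation.** Suppose some $R_\lambda$ were bounded on $\mathcal D_\sigma$ in the $L^p$ norm, with $q<p\le\infty$. By approximation it would be bounded on $H\cap L^p$. It is compact on $H$. An operator that is compact at one endpoint and bounded at the other is compact on the real interpolation spaces [C]. So $R_\lambda$ would be compact on
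$$Z=(H,H\cap L^p)_{s,q}\subset H\cap L^q,\qquad\frac1q=\frac{1-s}2+\frac sp.$$
The operator $I-\lambda R_\lambda=AR_\lambda$ is injective on $H$, so it would be invertible on $Z$. Then $A^{-1}f=(I-\lambda R_\lambda)^{-1}R_\lambda f\in L^q$, a contradiction.

Finally, suppose $e^{-tA}\mathbb P$ induced a $C_0$-semigroup on $Y$. By symmetry, $\|e^{-tA}g\|_\infty\le Ce^{\omega t}\|g\|_\infty$ for all $g\in\mathcal D_\sigma$ and some $\omega\ge0$. Taking Laplace transforms would make $R_\lambda$ bounded in $L^\infty$ for $\lambda>\omega$, which we have just excluded. ∎
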